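# Galois representations for torsion classes on hyperbolic 3-manifolds over non-CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field with one complex place which is quadratic over a totally real field $F\neq\mathbb Q$. We attach two-dimensional mod $\ell$ Galois representations to the Hecke eigenclasses, torsion or not, of congruence hyperbolic 3-manifolds over $K$ that contain totally geodesic surfaces. Here $\ell\ge5$ is prime to the discriminant and the level. Frobenius traces equal Hecke eigenvalues at all good primes whose norm is not $-1$ modulo $\ell$. The construction uses a theta lift from the homology of the manifold to the coherent $H^1$ of a Hilbert–Siegel variety of genus three in characteristic $\ell$.

## Introduction

Let $B$ be a quaternion algebra over a number field $K$, and put $H=B^\times/K^\times$. The torsion form of Langlands reciprocity, which goes back to Ash [Ash], predicts that each Hecke eigenclass in the mod $\ell$ cohomology of a congruence quotient for $H$ has a two-dimensional representation of $\mathrm{Gal}_K$ attached to it. The case of hyperbolic 3-manifolds has received particular attention [CV]. Their torsion homology is expected to grow exponentially [BV], so most eigenclasses should not lift to characteristic zero.

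We work under the following hypotheses.

- **(Fld)** $K$ has exactly one complex place and is quadratic over a totally real field $F\neq\mathbb Q$.
- **(Alg)** $B$ is ramified at all real places, and $B\simeq B_0\otimes_FK$ for a quaternion algebra $B_0$ over $F$.

Such a field is neither totally real nor CM. For a neat compact open subgroup $U=\prod U_w$, the quotient
$$X_U=H(K)\backslash\bigl(\mathbb H^3\times H(\mathbb A_{K,f})/U\bigr)$$
is a closed hyperbolic 3-manifold. Apart from the case $F=\mathbb Q$, the two hypotheses describe the arithmetic 3-manifolds containing totally geodesic surfaces [MR, §9.5]. The commensurability class of the Coxeter group $[3,5,3]$ is an example.

Let $\Sigma$ consist of $2$, the rational primes ramified in $K$, and those below a prime $w$ at which $B$ ramifies or $U_w$ is not hyperspecial. Call $w$ *good* if it does not lie above $\Sigma\cup\{\ell\}$. Write $\sigma$ for the nontrivial automorphism of $K/F$.

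**Theorem A** (Theorem 7.2). *Assume (Fld) and (Alg), and let $\ell\ge5$ be a prime outside $\Sigma$. Let $0\ne\alpha\in H^i(X_U,\overline{\mathbb F}_\ell)$ satisfy $T_w\alpha=a_w\alpha$ for all good $w$. Then there is a continuous semisimple representation*
$$\rho:\mathrm{Gal}_K\to\mathrm{GL}_2(\overline{\mathbb F}_\ell)$$
*with cyclotomic determinant, unramified at every good $w$, with the following properties.*

*(i) If $w$ is good and $\mathrm Nw\not\equiv-1\pmod\ell$, then*
$$\det(X-\rho(\mathrm{Frob}_w))=X^2-a_wX+\mathrm Nw.$$

*(ii) For every good $w$, the squares of the traces of $\rho(\mathrm{Frob}_w)$ and $\rho(\mathrm{Frob}_{\sigma w})$ are $a_w^2$ and $a_{\sigma w}^2$ in some order.*

For $\mathrm{GL}_2$ over CM fields, Galois representations in characteristic zero were constructed by theta lifting to $\mathrm{GSp}_4$ [HST, Ta2, Mok], and later in general in [HLTT]. Scholze [Sch] treated torsion classes over totally real and CM fields. He finds the manifold in the boundary of a Shimura variety, and no such description of our $X_U$ is available.

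The theorem falls short of the conjecture in one respect. At the primes with $\mathrm Nw\equiv-1$, a set of density $1/(\ell-1)$, we obtain only (ii). The theta lift multiplies $a_w$ by $1+\mathrm Nw$, so the method cannot see more there. We also do not treat level at $\ell$ or coefficients modulo $\ell^n$.

**Idea of proof.** We regard $X_U$ as a locally symmetric space for a quaternary quadratic space $V$ over $F$.

**Step 1: Define the lift.** For a polarized abelian scheme $A$ and a lattice $L\subset V$, the quadratic form gives a nondegenerate line bundle on $A\otimes L$. Restricting its cohomology to the zero section gives an algebraic counterpart of the Kudla–Millson kernel [KM]. In genus three this kernel turns $\alpha$ into a torsor under a line bundle. In genus one it is a form of Zwegers' indefinite theta functions [Zw]; compare also [Pol].

**Step 2: Prove that the torsor does not split.** A splitting would give a cocycle for $\alpha$ whose values along rational geodesics are coefficients of dihedral Hilbert modular forms. These forms have bounded ramification. We deduce that the cocycle is invariant under infinitely many local groups, which forces $\alpha$ to be Eisenstein.

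**Step 3: Extract $\rho$.** Following Serre and Ghitza [Se3, Gh], we restrict to superspecial points. We then lift to a form on $\mathrm{GSp}_6$ with a Steinberg component, to which a theorem of Kret and Shin [KS] attaches a $\mathrm{Spin}_7$-valued representation. Comparing quadratic twists of $\alpha$, a device due to Taylor [Ta2], splits off $\rho$.

## Notation

- $k=\overline{\mathbb F}_\ell$, and $\chi$ is the mod $\ell$ cyclotomic character. It has order $\ell-1\geq4$ on $\mathrm{Gal}_K$. Frobenius elements are arithmetic.
- $v_0$ is the real place of $F$ below the complex place of $K$, and $\mathbb H=\mathbb H^3$.
- $P$ is either $\{\ell\}$ or $\{\ell,p\}$, for a prime $p\notin\Sigma\cup\{\ell\}$ at which we want to control ramification.
- $R$ is the localization of $\mathcal O_F$ at the primes above $P$. The ring $\mathbb A$ consists of the finite adèles of $F$ away from $P$.
- $\nu$ denotes a similitude character.
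- Chains and Schwartz functions have coefficients in $k$.

## 1. Orthogonal groups and Eisenstein classes

Changing $B_0$ at places that do not split in $K$, we assume that it is split at $v_0$ and above $P$. Put
$$V=\{x\in B:\sigma x=\bar x\},\qquad Q=\mathrm{Nrd}.$$
This space has signature $(3,1)$ at $v_0$ and $(4,0)$ at the other real places. Its discriminant character is $\chi_{K/F}$. A maximal $R$-order of $B_0$ gives a self-dual $R$-lattice $L\subset V$. We have
$$G:=\mathrm{GSO}(V)=(B^\times\times F^\times)/K^\times,\qquad (b,t)x=t^{-1}b\,x\,\sigma(\bar b),$$
and $G$ modulo its centre is $H$. Put $G^1=\mathrm{SO}(V)$ and $\Gamma=G^1(R)$. After conjugating $U$, its component at $P$ comes from the chosen order.

Identify $\mathbb H$ with one sheet of the hyperboloid $Q=-1$ in $V_{v_0}$. Let $\mathrm{sgn}:G(R)\to\{\pm1\}$ record whether the two negative cones are exchanged. By the product formula, $\mathrm{sgn}$ is the restriction of the character $\xi(b,t)=\chi_{K/F}(t)$ of $G(\mathbb A)$.

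Choose a compact open subgroup $\mathcal K=\prod\mathcal K_v\subset\ker\xi$ that maps into $U$ and is neat at a place above $2$. With $\mathcal K^1=\mathcal K\cap G^1(\mathbb A)$, the manifold
$$Y=\Gamma\backslash\bigl(\mathbb H\times G^1(\mathbb A)/\mathcal K^1\bigr)$$
is a finite cover of a union of components of $X_U$.

A class in $H^1(X_U,k)$ is *Eisenstein* if on each component it vanishes on some congruence subgroup.

**Lemma 1.1.** *It suffices to prove Theorem A when $i=1$ and $\alpha$ is not Eisenstein.*

*Proof.* Poincaré duality reduces us to $i\le1$. The eigenvalues on $H^0$ are $\psi(w)(1+\mathrm Nw)$ with $\psi^2=1$, and $\rho=\psi\oplus\psi\chi$ works.

Suppose that $\alpha\in H^1$ is Eisenstein. The groups $\mathrm{SL}_2(\mathcal O_w)$ have no quotient of order $\ell$, and squares in $H(K)$ lift to $\mathrm{SL}_1(B)$. So $\alpha$ dies on $X_{U'}$ for a normal subgroup $U'$ that differs from $U$ only above $\Sigma$. By Hochschild–Serre its eigenvalues occur in $H^0(X_{U'},k)$. ∎

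From now on $\alpha\in H^1(X_U,k)$ is not Eisenstein. Translating by an element of $H(\mathbb A_{K,f})$ trivial at $P$, we assume that on the identity component it vanishes on no congruence subgroup.

Represent the Poincaré dual of $\alpha$ by a generic piecewise geodesic 2-cycle $a$. Thus $a$ avoids the countably many points of $\mathbb H$ defined by $F$-rational lines, and is transverse to the geodesics defined by $F$-rational planes. We also write $a$ for its pullback to $Y$.

## 2. Theta torsors

Let $S_g$ be the moduli scheme over $k$ of abelian varieties of dimension $g[F:\mathbb Q]$ up to prime-to-$P$ isogeny, equipped with

- an action of $R$ satisfying the usual determinant condition,
- a prime-to-$P$ polarization $\lambda$, and
- a symplectic isomorphism from $\mathbb A^{2g}$ to the rational Tate module away from $P$.

It is a connected limit of smooth varieties, with an action of $\mathrm{Sp}_{2g}(\mathbb A)$. Let $\omega$ be the Hodge line bundle. Since $F\ne\mathbb Q$, the boundary of the minimal compactification has codimension at least two [Lan]. Hence global functions on $S_g$ are constant, and line bundles at finite level have finite-dimensional spaces of sections.

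Let $V'$ be either $V$ or a plane in $V$ spanned by a unimodular sublattice. Put $L'=L\cap V'$. Let $n\in\{0,1\}$ be the number of negative directions of $V'$ at $v_0$.

Represent the universal object by an abelian scheme $A$. For a sufficiently divisible $\mathcal O_F$-lattice $L_0$ spanning $L'$, the form $\lambda\otimes Q$ is a symmetric homomorphism from $A\otimes L_0$ to its dual. Let $\mathcal L$ be the pullback of the Poincaré bundle along its graph. It is nondegenerate of index $ng$, and its degree is prime to $P$.

By Mumford [Mu1, Mu2], the direct image of $\mathcal L$ is a vector bundle in degree $ng$, with fibres irreducible under the theta group. As $L_0$ shrinks, the theta groups assemble into the Heisenberg group of $\mathbb A^{2g}\otimes V'$. Therefore
$$\varinjlim R\pi_*\mathcal L=\mathcal M^{-1}\otimes\mathcal S_g[-ng],\qquad \mathcal S_g=\mathcal S(V'(\mathbb A)^g),$$
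for a line bundle $\mathcal M=\mathcal M_{V'}$. We give $\mathcal S_g$ the Weil representation of $\mathrm{Sp}_{2g}(\mathbb A)\times\mathrm O(V')(\mathbb A)$, which makes $\mathcal M$ equivariant.

The group $\mathrm{SO}(L')$ acts on $\mathcal M$ by a character. Proposition 3.1 shows that it is $\mathrm{sgn}^{ng}$, and we move it to the other factor. Restriction to the zero section is then a morphism
$$\theta_g:\mathcal S_g\otimes\mathrm{sgn}^{ng}[-ng]\longrightarrow\mathcal M \tag{2.1}$$
in the derived category of $\mathrm{SO}(L')\times\mathrm{Sp}_{2g}(\mathbb A)$-equivariant sheaves, with the first group acting trivially on $\mathcal M$. By the Künneth formula, $\theta$ is multiplicative for orthogonal sums and for products of abelian varieties. The objects for $P=\{\ell,p\}$ come from those for $P=\{\ell\}$ by imposing hyperspecial level and the standard Schwartz function at $p$.

If $n=0$, the $\theta_g(\varphi)$ are sections of $\mathcal M$. They have no common zero, because they give the values of the sections of $\mathcal L$ at all prime-to-$P$ torsion points.

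Now let $V'=V$. Let $Z$ be a space with a $\Gamma$-covering that maps equivariantly to $\mathbb H$, for instance $Z=Y$. Then $\mathcal S_g\otimes\mathrm{sgn}^g$ is a local system on $Z$. The morphism (2.1) gives a map from its chain complex to an injective resolution of $\mathcal M$, taking $j$-chains to degree $g-j$. Consequently:

- a $(g-1)$-cycle $c$ defines an $\mathcal M$-torsor $\mathcal T(c)$ on $S_g$;
- a $g$-chain $b$ defines a section $s(b)$ of $\mathcal T(\partial b)$.

Both constructions are linear, equivariant for $\mathrm{Sp}_{2g}(\mathbb A)$, and compatible with pushforward in $Z$.

For a chain $c=\sum n_j(\Delta_j,h_j)$ on $Y$ and $\varphi\in\mathcal S_3^{\mathcal K^1}$, put
$$c\otimes\varphi=\sum n_j\,\xi(h_j)\,(\Delta_j,h_j)\otimes h_j\varphi .$$

**Definition 2.1.** A *splitting* is a linear, $\mathrm{Sp}_6(\mathbb A)$-equivariant choice of sections $\mu(\varphi)$ of $\mathcal T(a\otimes\varphi)$, for $\varphi\in\mathcal S_3^{\mathcal K^1}$.

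## 3. Fourier coefficients

Fix a complete algebraically closed extension $\mathbf C$ of $k((t))$. By the *cusp* of $S_g$ we mean the rigid space of totally degenerate abelian varieties with their standard level structure [FC]. Its functions are convergent series in monomials $q^T$ with $T\in\mathrm{Sym}_g(R)$. At each point
$$-\log|q^T|=\sum_{\tau:F\to\mathbb R}\mathrm{tr}(Y_\tau T^\tau)$$
for positive definite matrices $Y_\tau$. The cusp is stable under the unipotent radical $N(\mathbb A)$ of the Siegel parabolic and under $\mathrm{GL}_g(R)$.

For $x\in V^g$ let $T(x)$ be its Gram matrix for $Q$. Define $s_x:\mathbb H\to\mathbb R^g$ by $s_x(z)=((x_i,z))_i$, and put $D_x=s_x^{-1}(0)$.

**Proposition 3.1.** *Over the cusp, $\mathcal M$ has a canonical generator. For $V'=V$, the morphism $\theta_g$ is given there by the map of complexes*
$$C^\bullet(\mathbb R^g,\mathbb R^g\smallsetminus0)\otimes\mathcal S_g\to C^\bullet(\mathbb H;\mathcal O),\qquad \tau\otimes\varphi\mapsto\sum_{x\in L^g}\varphi(x)\,q^{T(x)}\,s_x^*\tau .$$
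*This description is compatible with $\Gamma$, $N(\mathbb A)$, $\mathrm{GL}_g(R)$ and products. The same holds for indefinite planes. For definite planes, $\theta_g(\varphi)=\sum\varphi(x)q^{T(x)}$.*

*Proof.* We treat $V'=V$; the other cases are the same or simpler. Work over an affinoid of the cusp, and put $E=V^g\otimes_{\mathbb Q}\mathbb R$. The abelian scheme $A\otimes L_0$ is the quotient of a split torus by a lattice $X_0\subset L^g$.

In the limit over $L_0$, the sections of $\mathcal L$ on the torus form the module $\mathbf M$ of everywhere convergent series $\sum_{x\in L^g}b_xq^{T(x)}\zeta^x$ supported on a lattice. The group $X_0$ acts by shifting the family $(b_x)$, and the zero section is $\zeta=1$. The torus is Stein, so
$$\varinjlim R\Gamma(\mathcal L)=\varinjlim C^\bullet(E\times\mathbb H;\mathbf M)^{X_0}.$$
Restriction to the zero section amounts to restricting to $\{0\}\times\mathbb H$ and setting $\zeta=1$.

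Put $\tilde s_x(y,z)=s_{x-y}(z)$. Let $\kappa(\tau\otimes\varphi)$ be the cochain with $b_x=\varphi(x)\,\tilde s_x^*\tau$. On a given simplex, $b_x\neq 0$ only if $x$ is within bounded distance of the positive definite subspace $\{y:s_y(z)=0\}$, for some $z$ in a compact set. So the series converges. The map $\kappa$ commutes with the Heisenberg group and has the stated compatibilities. Here $\Gamma$ acts on $\mathbb R^g$ through $\mathrm{sgn}$.

The source of $\kappa$ has cohomology $\mathcal S_g\otimes\mathrm{sgn}^g$ in degree $g$. By irreducibility it remains to show that $\kappa$ is nonzero on cohomology at each point. Fix $z$, and let $E_-=(\mathbb Rz)^g$. The Thom classes of the translates $x+E_-$, weighted by $\varphi'(x)$, form an $X_0$-invariant cocycle on $E$. Its values are bounded families $(b'_x)$ supported near $E_-$. The invariant pairing $\sum b_xb'_x$ converges, since $E_-$ is negative definite. Evaluating the cup product with $\kappa(\varphi)$ on $E/X_0$ gives
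$$\pm\sum_{x\bmod X_0}\varphi(x)\varphi'(x),$$
which is not identically zero. ∎

**Coefficients of sections.** Let $c$ be a $(g-1)$-cycle as in §2. Push each term $\Delta\otimes\varphi$ forward by the maps $s_x$ with $T(x)=T$, using the weights $\varphi(x)$. This gives a cycle of the pair $(\mathbb R^g,\mathbb R^g\smallsetminus0)$, taken modulo the twisted action of $\pm1$, which is harmless as $\ell$ is odd. By Proposition 3.1, the $T$-th coefficient of $\mathcal T(c)$ is the torsor of relative chains bounding this cycle, modulo boundaries.

We choose a base point in this torsor as follows. A part of the cycle that avoids $0$ is bounded by zero. A part that lies in a hyperplane through $0$ has a unique bounding class in each of the two closed half-spaces, and we take their average. This rule covers all $T$ when $g=1$. When $g=3$ and $c$ avoids the rational points, it covers all $T$ of rank at least two.

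In these cases a section $\mu$ of $\mathcal T(c)$ has coefficients $c_T(\mu)\in\mathbf C$. They have the following properties.

**(F1)** If $b=\sum\Delta_j\otimes\varphi_j$ and $T$ is nonsingular, then
$$c_T(s(b))=\sum_j\sum_{T(x)=T}\varphi_j(x)\,(\Delta_j\cdot D_x).$$
For $g=1$ this holds for all $T$, with $[z,z']\cdot D_y=\frac12\bigl(\mathrm{sign}(y,z')-\mathrm{sign}(y,z)\bigr)$.

**(F2)** If $\mu$ is a splitting, then $c_T(\mu(\varphi))$ depends only on the restriction of $\varphi$ to $\{x:T(x)=T\}$. For $m\in\mathrm{GL}_3(R)$,
$$c_{{}^tmTm}(\mu(\varphi))=\mathrm{sign}_{v_0}(\det m)\,c_T\bigl(\mu(\varphi(\,\cdot\,m))\bigr).$$
These two assertions are the equivariance under $N(\mathbb A)$ and $\mathrm{GL}_3(R)$.

**(F3)** Let $T\in\mathrm{Sym}_2(R)$ be totally positive. Restrict $\mathcal T(a\otimes\varphi)$ to the product of the cusp of $S_2$ with $S_1$, and take the $T$-th coefficient. The result is the torsor on $S_{1,\mathbf C}$ of the following 0-cycle: intersect each term $\Delta\otimes\varphi'$ with the geodesics $D_x$, where $x\in L^2$ and $T(x)=T$, and give the intersection the coefficient $\varphi'(x,\cdot)$. The identification is $\mathrm{SL}_2(\mathbb A)$-equivariant. If a section $\mu$ induces $\mu_T$, then
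$$c_r(\mu_T)=\sum_{b\in R^2}c_{\left(\begin{smallmatrix}T&b\\{}^tb&r\end{smallmatrix}\right)}(\mu).$$

To see (F3), note that $\theta_3=\theta_2\otimes\theta_1$ on the product, and that capping with the Thom class of $D_x$ is transverse intersection. At the cusp of $S_1$ the maps $\kappa$ multiply, and half-spaces correspond to half-lines.

**Lemma 3.2.** *Let $P=\{\ell\}$. For some power $e$ of $\ell$ there is an equivariant isomorphism $\mathcal M^e\simeq\omega^{e\dim V'/2}$.*

*Proof.* Let $d$ be the relative dimension of $A\otimes L_0$. Pulling back by multiplication by $2$ shows that $\pi_*(c_1(\mathcal L)^{d+1})$ is torsion. By Grothendieck–Riemann–Roch, $\mathcal M\otimes\omega^{-\dim V'/2}$ is then torsion at finite level.

A suitable $e$-th power has order prime to $\ell$, so it is trivialized by a cyclic étale cover of degree prime to $\ell$. This cover lifts to characteristic zero, since there are smooth toroidal compactifications. It is a congruence cover by [BMS, Se1]. Its level is prime to $\ell$ because $\mathrm{Sp}_{2g}(\mathcal O_F\otimes\mathbb Z_\ell)$ is perfect.

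So the bundle is trivial on $S_g$. A generator is invariant, as $\mathrm{Sp}_{2g}(\mathbb A)$ has no nontrivial smooth characters. ∎

## 4. Similitudes and Hecke eigenvalues

In this section $g=3$ and $V'=V$. We use the tower prime to $\ell$, and keep all data hyperspecial at $p$ if $p\in P$. Until Proposition 4.3, $R$ and $\mathbb A$ refer to $\{\ell\}$.

Let $\mathbb G\subset\mathrm{GSp}_6(\mathbb A)$ be the subgroup with similitude in $\nu G(\mathbb A)$. Let $\widetilde S=S_3\times^{\mathrm{Sp}_6(\mathbb A)}\mathbb G$ be the moduli scheme in which the level structure may have any such multiplier. The group $\mathsf D=\nu G(R)$ acts on $\widetilde S$ by scaling $\lambda$. By the norm theorems of Hasse and Eichler, $\mathsf D$ consists of the totally positive units of $R$ lying in $\nu G(\mathbb A)$.

The Weil representation extends to the group $\mathcal R$ of pairs $(g,h)$ for which $g\otimes h$ is an isometry [Ro]. We use the unitary normalization. In it, a pair whose $g$ is the identity on one standard Lagrangian and a scalar on the other acts by $\varphi\mapsto|\nu(h)|^{-3}\varphi(h^{-1}\,\cdot)$.

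The constructions of §2 extend to $\widetilde S$ as follows. On the component with multiplier $c$, each $h\in G(\mathbb A)$ with $\nu(h)=c^{-1}$ identifies the theta group with the standard Heisenberg group. Replace $G^1(\mathbb A)$ by the set of these $h$ in the definition of $Y$, and pull $a$ back from $X_U$.

An element $\gamma\in G(R)$ identifies the data for $\lambda$ with those for $\nu(\gamma)^{-1}\lambda$. So $\mathcal M$ and $\mathcal T(a\otimes\varphi)$ are $\mathsf D$-equivariant. The centre of $\mathbb G$ fixes the class of the torsor, because it acts by $\chi_{K/F}^3$ in the Weil representation and by $\chi_{K/F}$ through $\xi$.

For a principal congruence subgroup $\mathcal K'\subset\mathbb G$ put
$$H^j(\mathcal K')=H^j(\widetilde S/\mathcal K',\mathcal M)^{\mathsf D}.$$
Squares of the units of $\mathcal O_F$ lying in $\mathcal K'$ act trivially. Modulo these, $\mathsf D$ permutes the components with finitely many orbits, and its stabilizers are finite 2-groups. So taking $\mathsf D$-invariants is exact here, and $H^0(\mathcal K')$ is finite-dimensional.

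**Lemma 4.1.** *There is a $\mathbb G$-equivariant isomorphism $\mathcal M^e\simeq\omega^{2e}$ on $\widetilde S$, under which the actions of $\mathsf D$ differ by a power of $\mathrm N_{F/\mathbb Q}$.*

*Proof.* Induce the isomorphism of Lemma 3.2. At the cusp it is $N(\mathbb A)$-invariant, so it matches the canonical generators up to a constant. Compose $\delta\in\mathsf D$ with the element of $\mathbb G$ that is the identity on one Lagrangian and restores the multiplier by a scalar on the other. The composite preserves the cusp. By the formula for $\kappa$, it multiplies both generators by integral powers of $\mathrm N_{F/\mathbb Q}\delta$. ∎

Let $c_w\in\mathrm{SL}_2(k)$ be semisimple of trace $a_w\,\mathrm Nw^{-1/2}$. Consider the map
$$\iota:\mathrm{SL}_2^3=\mathrm{Spin}_4\times\mathrm{Spin}_3\to\mathrm{Spin}_7.$$
Its kernel is generated by $(-1,-1,-1)$, and the spin representation pulls back to $(\mathrm{std}_1\oplus\mathrm{std}_2)\otimes\mathrm{std}_3$.

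We define a system of Hecke eigenvalues $\mathfrak m$ at almost all places $v$ of $F$, including those above $p$. Put $q=\mathrm Nv$.

- The centre acts trivially.
- If $v=ww'$ splits in $K$, the Satake parameter is
$$s_v=\iota\bigl(c_w,c_{w'},\mathrm{diag}(q^{1/2},q^{-1/2})\bigr).$$
- If $v=w$ is inert, we prescribe only the Satake parameter for $\mathrm{Sp}_6$. Its eigenvalues are those of $c_w$, formed with $\mathrm Nw^{1/2}=q$, together with $-q,-q^{-1},-1,-1,1$.

**Lemma 4.2.** *At the places where $\varphi$ and all levels are standard, the class of $\mathcal T(a\otimes\varphi)$ is a Hecke eigenvector, possibly zero, with eigenvalues $\mathfrak m$.*

*Proof.* The class depends only on the image of $[a]$ in the homology of $\Gamma$ with coefficients in the Weil representation. So it suffices to have identities for the action of the two Hecke algebras on the standard vector. These may be checked in characteristic zero.

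For $\mathrm{Sp}_6$ they are Rallis's unramified theta correspondence [Ra]. It takes the parameter $\phi$ of $\xi\alpha$ to $\chi_{K/F}\otimes(\phi\oplus\mathrm{diag}(q,1,q^{-1}))$, which gives the stated values. At a split place it remains to treat the minuscule operator $\mathbf T_v$, whose Satake transform is $q^3\,\mathrm{tr\,spin}$. We verify the Eichler commutation relation
$$\mathbf T_v\longleftrightarrow q^2(q+1)(T_w+T_{w'}).$$

Let $M$ be the standard symplectic lattice. Let $L_1\subset V_v$ be self-dual for $\varpi Q$. For lattices $M',L'$ with self-dual tensor product, let $e(M',L')$ be the corresponding $\mathcal R$-translate of the standard vector. These are unit vectors with positive mutual inner products. The claim is
$$\sum_{M'}e(M',L_1)=q^2(q+1)\sum_{L'}e(M,L'),$$
where $M'/\varpi M$ and $L'/\varpi L_1$ run over the maximal isotropic subspaces.

All these vectors lie in a finite Weil representation, which we realize on functions of $(y_1,y_2)\in(M/\varpi M)^2$. The terms on the left are $q^{-3}$ times the indicator functions of $(M'/\varpi M)^2$. The terms on the right are:

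- the function $\delta_0$;
- $q^{-3}$ times the indicator functions of the $q+1$ subspaces $a_1y_1+a_2y_2=0$;
- the $q$ functions $q^{-6}\psi(t\langle y_1,y_2\rangle)$, where $\psi$ is an additive character of $\mathbb F_q$.

Both sums vanish unless $\langle y_1,y_2\rangle=0$. On isotropic pairs of rank $2,1,0$, the left sum is $q^{-3}(q+1)$ times
$$1,\qquad q^2+1,\qquad (q^2+1)(q^3+1),$$
and the right sum is $q^{-5}$ times the same numbers. ∎

We say that $\mathfrak m$ *occurs* in a Hecke module if there is a nonzero eigenvector with these eigenvalues at almost all places and at those above $p$.

**Proposition 4.3.** *If $\mathfrak m$ occurs in no $H^0(\mathcal K')$ and in no $H^1(\mathcal K')$, then a splitting exists for the set $P$.*

*Proof.* Let $\mathsf S$ be a large finite set of places away from $P$, and use standard data outside $\mathsf S$. Let $\mathcal S_{\mathsf S}$ be the space of $\mathcal K^1$-invariant Schwartz functions at $\mathsf S$. The group
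$$J=\{g\in\mathrm{GSp}_6(F_{\mathsf S}):\nu(g)\in\nu(\mathcal K_{\mathsf S})\}$$
acts on $\mathcal S_{\mathsf S}$ through $\mathcal R$. The torsors form a $J\times\mathsf D$-equivariant extension of the constant sheaf $\mathcal S_{\mathsf S}$ by $\mathcal M$. By the proof of Lemma 4.2, its class is killed by the Hecke ideal $\mathfrak m$.

Put $M=\varinjlim H^0(\mathcal K')$, the limit being over levels at $\mathsf S$. By the hypothesis on $H^1$, each torsor has a $\mathsf D$-invariant section at finite level. So the extension comes from an extension
$$0\to M\to\mathcal E\to\mathcal S_{\mathsf S}\to0$$
of smooth $J$-modules, whose class is again killed by $\mathfrak m$.

The admissible module $M$ is the direct sum of its generalized Hecke eigenspaces $M_{\mathfrak n}$. On each of them some element of $\mathfrak m$ is invertible. Hence each projection $M\to M_{\mathfrak n}$ extends to $\mathcal E$. By admissibility, $M$ is the space of smooth vectors in $\prod M_{\mathfrak n}$, so these maps give a retraction $\mathcal E\to M$.

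Restrict to $S_3$. For each $\mathsf S$, the $\mathrm{Sp}_6(F_{\mathsf S})$-equivariant splittings form a nonempty affine space. It is linearly compact, since $\mu(\varphi)$ must be fixed by the stabilizer of $\varphi$. The inverse limit over $\mathsf S$ is therefore nonempty. ∎

## 5. Superspecial points and Galois representations

Let $I$ be the group of $F$-linear quasi-isogenies of a superspecial point of $S_3$ that preserve $\lambda$ up to $F^\times$. It is an inner form of $\mathrm{GSp}_6$, compact modulo centre at infinity and split at the finite places prime to $\ell$. Let $\bar I$ be its adjoint group.

**Lemma 5.1.** *If $\mathfrak m$ occurs in $H^0(\mathcal K')$ or $H^1(\mathcal K')$, then it occurs in the space of locally constant $k$-valued functions on $\bar I(F)\backslash\bar I(\mathbb A_{F,f})$, at a level hyperspecial above $p$.*

*Proof.* Let $S$ be a component of $\widetilde S/\mathcal K'$, of dimension $d$. Let $Z_j$ be the union of the Ekedahl–Oort strata of dimension at most $j$ in its minimal compactification $S^{\min}$. By Boxer [Bo], $Z_{j-1}$ is the zero locus in $Z_j$ of a section of a power of the ample bundle $\omega$. Thus $Z_1$ is a set-theoretic complete intersection, and $Z_1\smallsetminus Z_0$ is affine. The set $Z_0$ is the superspecial locus. A stratum meeting the boundary has positive $\ell$-rank and dimension at least three, so $Z_1\subset S$.

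We claim that every formal section along $Z_1$ of a vector bundle $\mathcal V$ on $S$ extends uniquely to $S$. Choose a finite map $S^{\min}\to\mathbb P^d$ for which $Z_1$ is the preimage of a line. The direct image of $\mathcal V$ is a reflexive sheaf on $\mathbb P^d$, hence the kernel of a map between sums of line bundles. For $\mathcal O(n)$ the claim follows by expanding in the coordinates normal to the line. The general case follows by left exactness.

Apply the claim to extensions of $\mathcal O$ by $\mathcal M$. It shows that a nonzero class in $H^1(S,\mathcal M)$ is nonzero on some infinitesimal neighbourhood $Z'$ of $Z_1$. Moreover $H^1(Z',\mathcal M)$ is a quotient of the local cohomology $H^1_{Z_0}(Z',\mathcal M)$. A nonzero class in $H^0$ is detected by its Taylor series along $Z_0$.

All these maps commute with the Hecke correspondences and with $\mathsf D$. Filtering by powers of the ideal of $Z_0$, we find $\mathfrak m$ in the sections of an equivariant sheaf on $Z_0/\mathsf D$. This set is a union of double coset spaces for the subgroup of $I$ with similitudes in $\nu G(\mathbb A)$. By Serre–Tate theory and Lemma 4.1, a congruence subgroup at $\ell$ acts trivially on the stalks. Here we use that $k^\times$ has no $\ell$-torsion.

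Take a coordinate of an eigenvector and extend it by zero. The result is an eigenfunction on $I(F)\backslash I(\mathbb A_{F,f})$. The centre acts trivially on it at almost all places, hence at all places. ∎

We use the following case of [KS, Theorem A]. Let $\pi$ be a cohomological cuspidal representation of $\mathrm{GSp}_6(\mathbb A_F)$ with trivial central character, which is a twist of the Steinberg representation at some finite place. Then there is a continuous homomorphism $\mathrm{Gal}_F\to\mathrm{Spin}_7(\overline{\mathbb Q}_\ell)$ with this property: if a rational prime other than $2$ and $\ell$ is unramified for $F$ and $\pi$, then above it the homomorphism is unramified and its semisimplified Frobenius classes are the Satake parameters.

**Proposition 5.2.** *Under the hypothesis of Lemma 5.1 there is a continuous homomorphism $r:\mathrm{Gal}_F\to\mathrm{Spin}_7(k)$ which, at almost all places and at all places above $p$, is unramified with semisimplified Frobenius classes given by $\mathfrak m$.*

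*Proof.* Fix a place $\mathfrak l\mid\ell$ and a neat level away from $\mathfrak l$ at which $\mathfrak m$ occurs. Let $M\neq0$ be the $\mathfrak m$-part of the space of functions of arbitrary level at $\mathfrak l$. It is admissible, and injective over each compact open subgroup of $\bar I(F_{\mathfrak l})$. So $c=\mathrm{vol}(J)\dim M^J$ is a positive constant as $J$ runs over the open pro-$\ell$ subgroups.

Let $J_f$ be the parahoric subgroups attached to the faces $f$ of an alcove. Choose $N>1$ divisible by the orders of all their elements of finite order prime to $\ell$. Let $\Xi$ be the algebraic representation whose highest weight is $N-1$ times the half sum of the positive roots at the embeddings above $\mathfrak l$, and zero at the others.

By Weyl's formula, the character of $\Xi$ vanishes on the nontrivial elements of $J_f$ of order prime to $\ell$. By Brauer characters, the $\mathfrak m$-part of the space of characteristic zero forms of weight $\Xi$ and level $J_f$ has dimension $c\dim\Xi/\mathrm{vol}(J_f)$.

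The sum $\sum_f(-1)^{\dim f}\mathrm{vol}(J_f)^{-1}$ is nonzero [Se2, §3]. Hence some automorphic representation $\pi'$ lifting $\mathfrak m$ satisfies
$$\sum_f(-1)^{\dim f}\dim(\pi'_{\mathfrak l})^{J_f}\ne0 .$$
By Casselman's theorem [BW, XI.3], $\pi'_{\mathfrak l}$ is an unramified twist of the trivial or the Steinberg representation. Strong approximation and $\Xi\neq1$ exclude the first case.

Next compare the trace formulas of $I$ and $\mathrm{GSp}_6$. Use Lefschetz functions at $\mathfrak l$ and at infinity, and arbitrary spherical functions at the unramified places. At the other places use the characteristic function of the level and its transfer. By [KS, Lemmas 6.1 and 6.2], the two cuspidal traces agree up to a nonzero constant. On $I$, all terms with the Satake parameters of $\pi'$ have the same sign. So these parameters belong to a cohomological cuspidal $\pi$ on $\mathrm{GSp}_6$ which is a twist of the Steinberg representation at $\mathfrak l$.

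Apply the theorem quoted above, conjugate the image into $\mathrm{Spin}_7(\overline{\mathbb Z}_\ell)$, and reduce. ∎

We also need a statement in genus one. Let $W\subset V$ be an indefinite plane spanned by a unimodular sublattice, and let $E/F$ be its discriminant field. Let $v$ be an unramified place of degree one, outside $P$ and prime to $2$, that splits in $E$. Write $\mathfrak p$ for its maximal ideal.

Let $\beta\ne1$ be a character of $1+\mathfrak p$ of conductor $\mathfrak p^c$. A vector has *type $\beta$* if

- $\mathrm{diag}(x,x^{-1})$ acts on it by $\beta(x)$ for $x\in1+\mathfrak p$, and
- for some $j$, it is fixed by the upper and lower unipotent matrices with entries in $\mathfrak p^j$ and $\mathfrak p^{c-j}$ respectively.

**Lemma 5.3.** *Fix a level away from $v$. Suppose that a nonzero $f\in H^0(S_1,\mathcal M_W)\otimes\mathbf C$ has this level and has type $\beta$. Suppose also that $f$ is a Hecke eigenvector with parameter $\mathrm{diag}(1,-1)\in\mathrm{PGL}_2$ at almost all places inert in $E$. Then the order of $\beta$ is bounded in terms of $W$, $v$ and the level.*

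*Proof.* We may assume that $f$ is defined over $k$. Take its leading Taylor coefficient at the superspecial points and use Lemma 3.2. This gives a function with the same properties on the norm one group of a totally definite quaternion algebra, with some level at $\ell$.

Lift its eigenvalues to characteristic zero, keeping the type. Extend the resulting automorphic representation to the multiplicative group and apply Jacquet–Langlands. We obtain a Hilbert eigenform of weight two whose adjoint lift has bounded conductor away from $v\ell$. At $v$ it is a principal series $\mathrm{Ind}(\mu_1,\mu_2)$ with $\mu_1/\mu_2=\beta^{\pm1}$ on $1+\mathfrak p$.

Its semisimplified mod $\ell$ Galois representation [Ca, Ta1] has trace zero at almost all inert places. It is therefore induced from a character $\psi$ of $E$. Let $\psi^-$ be the quotient of $\psi$ by its conjugate. By local-global compatibility, $\psi^-$ has bounded conductor away from $v$; at $\ell$ it is automatically tame. At the two places above $v$ its wild parts are $\beta$ and $\beta^{-1}$.

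Since $v_0$ splits in $E$, there is a unit $\epsilon$ of relative norm one and infinite order. A fixed power of it is totally positive and congruent to $1$ modulo $v$ and the bounded conductor. For this power, class field theory gives $\beta(\epsilon)^2=1$. As $v$ has degree one, $\epsilon^2$ topologically generates an open subgroup of $1+\mathfrak p$. ∎

## 6. Non-existence of splittings

Suppose that $\mu$ is a splitting. We derive a contradiction.

A point or a geodesic of $\mathbb H$ is *unimodular* if it is defined by a unimodular sublattice of $L$. Let $z$ be a unimodular point and $x$ a basis of $z^\perp\cap L$. The group $G^1(\mathbb A)$ acts simply transitively on the adelic triples with Gram matrix $T(x)$. By (F2) there is a unique function $u(z,\cdot)$ with
$$c_{T(x)}(\mu(\varphi))=o(x)\sum_{h\in G^1(\mathbb A)/\mathcal K^1}\xi(h)\,u(z,h)\,\varphi(h^{-1}x), \tag{6.1}$$
where $o(x)=\pm1$ is the local degree of $s_x$ at $z$.

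By (F2), $u$ does not depend on the basis. Replacing $x$ by $\gamma x$ shows that $u(\gamma z,\gamma h)=u(z,h)$ for $\gamma\in\Gamma$. If $a$ were the boundary of a 3-chain $c$ and $\mu(\varphi)=s(c\otimes\varphi)$, then by (F1) $u$ would be the multiplicity of $c$.

Let $\alpha(z,z';h)$ be the intersection number of $a$ with $[z,z']\times\{h\}$. We fix its sign so that it equals $u(z',h)-u(z,h)$ in the case just described. Define
$$\Lambda(z,z';h)=\alpha(z,z';h)-u(z',h)+u(z,h).$$
This function is $\Gamma$-invariant and satisfies
$$\Lambda(z,z';h)+\Lambda(z',z'';h)=\Lambda(z,z'';h).$$

Let $\mathcal V$ be the set of places of $F$ above the rational primes that split completely in $K$. We omit $2$, $P$, and the finitely many primes above which $\mathcal K$ is not hyperspecial. Fix $v\in\mathcal V$ and $h^v\in G^1(\mathbb A^v)$. We regard $\Lambda(z,z';\cdot)$ as a function of $h_v\in G^1(F_v)$.

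**Lemma 6.1.** *Let $z,z'$ be unimodular points on a unimodular geodesic whose plane $W$ is split at $v$. Then $\Lambda(z,z';\cdot)$ is left invariant under an open subgroup of $\mathrm{SO}(W_v)$.*

*Proof.* Put $\mathsf T=\mathrm{SO}(W)$ and $\mathsf T_h=\mathsf T(\mathbb A)\cap h\mathcal K^1h^{-1}$. The factor $\mathsf T_h^v$ does not depend on $h_v$. Identify $\mathsf T(F_v)$ with $F_v^\times$. Choose $\epsilon\in\mathsf T(R)$ of infinite order with
$$\mathrm{sgn}\,\epsilon=1,\qquad \epsilon^v\in\mathsf T_h^v,\qquad \epsilon_v\in1+\mathfrak p.$$

*A modular form.* Let $x$ be a basis of $W^\perp\cap L$, and put $T=T(x)$. Fix $h$. Given $\varphi_1\in\mathcal S(V(\mathbb A))^{\mathsf T_h}$, choose $\varphi\in\mathcal S_3^{\mathcal K^1}$ such that

- $(h\varphi)(x,\cdot)=\varphi_1$, and
- $\varphi(x',\cdot)=0$ whenever $T(x')=T$ and $x'\notin\mathcal K^1h^{-1}x$.

The group $\Gamma$ is transitive on the pairs in $L$ with Gram matrix $T$, with stabilizer $\mathsf T(R)$. So the 0-cycle in (F3) is
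$$a_T(\varphi_1)=\sum n(y,t)\,\xi(th)\,(y,t)\otimes t\varphi_1 .$$
Here $(y,t)$ runs over the points where the circles $\mathsf T(R)\backslash(D_x\times\mathsf T(\mathbb A)/\mathsf T_h)$ meet $a$, and $n(y,t)$ is the local intersection number. By $N(\mathbb A)$-equivariance, the section $\mu_T(\varphi_1)$ of $\mathcal T(a_T(\varphi_1))$ does not depend on the choice of $\varphi$.

Push forward to the circles obtained by enlarging $\mathsf T_h$ to $\mathsf T_h^v\times\mathcal O_v^\times$. There we have
$$a_T(\epsilon\varphi_1)-a_T(\varphi_1)=\partial b,\qquad b=\sum n(y,t)\,\xi(th)\,([y,\epsilon^{-1}y],t)\otimes t\varphi_1 .$$
Hence
$$\Phi(\varphi_1)=\mu_T(\epsilon\varphi_1)-\mu_T(\varphi_1)-s(b)$$
is a section of $\mathcal M_V$ on $S_{1,\mathbf C}$. It depends $\mathrm{SL}_2(\mathbb A)$-equivariantly on $\varphi_1$.

*Its coefficients.* Take $\varphi_1=\varphi_\perp\otimes\varphi_W$, according to $V=W^\perp\oplus W$. Since $T$ is unimodular, each matrix in the sum in (F3) becomes block diagonal under a unipotent element of $\mathrm{GL}_3(R)$. So (F1)–(F3) give a factorization of $q$-expansions
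$$\Phi(\varphi_\perp\otimes\varphi_W)=\theta_1(\varphi_\perp)\,f(\varphi_W).$$
The sections $\theta_1(\varphi_\perp)$ have no common zero. Thus $f(\varphi_W)$ is a section of $\mathcal M_W$, and $f$ is equivariant.

Let $y_0$ generate $z^\perp\cap W\cap L$. The group $\mathsf T(R)$ is simply transitive on the vectors of $W\cap L$ of norm $Q(y_0)$. By (6.1) and (F1), the coefficient of $q^{Q(y_0)}$ in $f(\varphi_W)$ is
$$\pm\sum_{t\in\mathsf T(\mathbb A)/\mathsf T_h}\xi(th)\,\Lambda(z,\epsilon z;th)\,\varphi_W(t^{-1}y_0). \tag{6.2}$$
Indeed, the two terms $\mu_T$ contribute $u(\epsilon z,th)-u(z,th)$. The term $s(b)$ counts the intersection points lying between $z$ and $\epsilon z$.

*The bound.* Away from $v$, fix a $\mathsf T_h^v$-invariant function $\varphi_W^v$ that restricts on the orbit of $y_0$ to the indicator function of $\mathsf T_h^vy_0$. It is standard almost everywhere. Hence $f(\varphi_W)$ has parameter $\mathrm{diag}(1,-1)$ at almost all places inert in $E$.

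At $v$, take coordinates with $Q=y_1y_2$ and $y_0=(1,*)$. Let $\beta\neq1$ be a character of $1+\mathfrak p$ that is trivial on $\mathsf T_{h,v}\cap(1+\mathfrak p)$. Extend it trivially to the roots of unity. Put
$$\varphi_{W,v}(y_1,y_2)=\beta(y_1)\,\mathbf 1_{\mathsf T_{h,v}(1+\mathfrak p)}(y_1)\,\mathbf 1_{\mathfrak p^{-j}}(y_2),$$
where $Q(y_0)\in\mathfrak p^{-j}$. This vector has type $\beta$, and (6.2) is the $\beta$-component of $t\mapsto\Lambda(z,\epsilon z;th)$.

By Lemma 5.3, only characters of bounded order occur in $\Lambda(z,\epsilon z;\cdot)$, with a bound independent of $h_v$. The same holds for $z'$. Finally,
$$\Lambda(z,z';\epsilon_v^{-1}h)-\Lambda(z,z';h)=\Lambda(z',\epsilon z';h)-\Lambda(z,\epsilon z;h).$$
So a character occurring in $\Lambda(z,z';\cdot)$ either has bounded order or is trivial on $\epsilon_v$. There are finitely many such characters. ∎

**Lemma 6.2.** *For all unimodular points $z,z'$, the function $\Lambda(z,z';\cdot)$ is left invariant under $\mathrm{Spin}(V_v)$.*

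*Proof.* Given $z\neq z'$, there is a unimodular point $z''$ off their geodesic which is joined to both by unimodular geodesics split at $v$. To find it, use weak approximation. Choose a vector that is negative at $v_0$, has unit norm and is orthogonal to $z$ and $z'$ modulo the primes above $P$, and is close at $v$ to an isotropic vector orthogonal to neither.

Using this once, we may assume that $z,z'$ satisfy the hypothesis of Lemma 6.1, with plane $W$. Using it again, we complete them to a triangle all of whose sides satisfy that hypothesis. We write $z,z',z''$ also for rational vectors spanning the three lines. Put
$$F_1=\Lambda(z,z';\cdot),\qquad F_2=\Lambda(z,z'';\cdot),\qquad F_3=\Lambda(z',z'';\cdot),$$
so that $F_1=F_2-F_3$.

The plane $W_v^\perp$ is split. Let $e_+,e_-$ be an isotropic basis. Both coordinates of the projection of $z''$ are nonzero, since $W^\perp$ is anisotropic over $F$.

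Choose $s\in\mathrm{SO}(W^\perp)(R)$ lying in $h^v\mathcal K^1(h^v)^{-1}$ away from $v$, with $se_+=\varsigma e_+$ and $|\varsigma|_v<1$. It fixes $z$ and $z'$, so $F_1(s_vg)=F_1(g)$. For $y\in W_v$ put $n(y)=\exp(y\wedge e_+)$.

For $c\in F_v$, the elements $t_j=\exp(c\,\varsigma^j z\wedge z'')$ tend to $1$ in the torus of the side $zz''$. Their conjugates $s_v^{-j}t_js_v^j$ tend to $n(c'z)$, where $c'$ is a fixed nonzero multiple of $c$. By Lemma 6.1, for given $g$ and $c'$ and all large $j$,
$$F_2(s_v^j\,n(c'z)\,g)=F_2(s_v^jg).$$
The same holds for $F_3$ with $z'$ in place of $z$.

Write $\partial_yF(g)=F(n(y)g)-F(g)$. Since $F_1$ is invariant under $s_v$, we obtain
$$\partial_{cz}\,\partial_{c'z'}F_1=0\qquad(c,c'\in F_v).$$

For fixed $g$, the function $y\mapsto F_1(n(y)g)$ is invariant under a lattice in $W_v$. Its Fourier transform is thus a compactly supported distribution. The last equation shows that its support lies in $z^\perp\cup z'^\perp$.

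By Lemma 6.1 for $F_1$, the same equation holds with $tz,tz'$ in place of $z,z'$, for $t\neq1$ close to $1$ in $\mathrm{SO}(W_v)$. The four lines are distinct, so the support is contained in $\{0\}$. Hence $F_1$ is invariant under all $n(y)$.

Exchanging $e_+$ and $e_-$ gives invariance under the opposite unipotent group. These two groups generate the image of $\mathrm{Spin}(V_v)=\mathrm{SL}_2(F_v)^2$. ∎

**Theorem 6.3.** *There is no splitting. Consequently a homomorphism $r$ as in Proposition 5.2 exists.*

*Proof.* Let $\Gamma_1\subset\mathrm{SL}_1(B)=\mathrm{Spin}(V)$ consist of the elements that are integral at $P$ and lie in $\mathcal K$ at the places outside $\mathcal V$. Fix a unimodular point $z$, and put $c(\gamma)=\Lambda(z,\gamma z;1)$. Lemma 6.2 holds for every $v\in\mathcal V$ and every $h^v$, so for $\gamma,\gamma'\in\Gamma_1$,
$$c(\gamma\gamma')=c(\gamma)+\Lambda(z,\gamma'z;\gamma^{-1})=c(\gamma)+c(\gamma').$$
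If $\gamma$ lies in $\mathcal K$ at all places, the terms $u$ cancel and $c(\gamma)=\pm\alpha(\gamma)$.

The group $\Gamma_1$ is $S$-arithmetic over $K$, where $S$ consists of the infinite places and the places above $\mathcal V$. The algebra $B$ is split at the finite places of $S$. Moreover $S$ contains almost all primes of $K$ that split completely in the Galois closure of $K/\mathbb Q$, so it almost contains a generalized arithmetic progression. For such $S$, Prasad and Rapinchuk [PR] prove that the congruence kernel is trivial. Their standing hypothesis, the Margulis–Platonov property, is known for $\mathrm{SL}_1(B)$.

The class $\alpha$ takes finitely many values on its arithmetic group. Compose $c$ with an additive map to a finite group that is injective on those values. Then $\alpha$ vanishes on a congruence subgroup of $\mathrm{SL}_1(B)$. Taking squares, it vanishes on a congruence subgroup of $H$. This contradicts the assumption made in §1.

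The second assertion follows from Propositions 4.3 and 5.2. ∎

## 7. Construction of the two-dimensional representation

Let $\eta$ be a quadratic character of $\mathrm{Gal}_K$ unramified at $\ell$. Pull $\alpha$ back to a smaller level and multiply it by $\eta\circ\mathrm{Nrd}$. The result is a non-Eisenstein class with eigenvalues $\eta(w)a_w$. Let $r_\eta$ be the homomorphism that Theorem 6.3 attaches to it. Let $R_\eta$ be the semisimplification of $\mathrm{spin}\circ r_\eta|_{\mathrm{Gal}_K}$.

By Chebotarev's theorem, $R_\eta$ does not depend on $P$. Let $w$ be a good prime, and suppose that $\eta$ is unramified above its residue characteristic $p$. Taking $P=\{\ell,p\}$, we see that $R_\eta$ is unramified at $w$, and that $R_\eta(\mathrm{Frob}_w)$ has the eigenvalues of
$$\bigl(\eta(w)c_w\oplus\eta(\sigma w)c_{\sigma w}\bigr)\otimes\mathrm{diag}(\mathrm Nw^{1/2},\mathrm Nw^{-1/2}). \tag{7.1}$$
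For inert $w$ this follows by squaring. If an element of $\mathrm{Spin}_7$ has eigenvalues $t_1^{\pm1},t_2^{\pm1},t_3^{\pm1},1$ in $\mathrm{SO}_7$, then its square has spin eigenvalues $t_1^{\pm1}t_2^{\pm1}t_3^{\pm1}$.

Fix an open subgroup $\mathcal N\subset\mathrm{Gal}_K$, normal in $\mathrm{Gal}_F$, on which $r_1$ and $\chi$ are trivial. Put $\eta^*=\eta\eta^\sigma$.

**Lemma 7.1.** *Suppose that $\eta^*|_{\mathcal N}\neq1$. Then there is a semisimple $\rho_\eta:\mathrm{Gal}_K/\mathcal N\to\mathrm{GL}_2(k)$ of determinant $\chi$ such that*
$$R_\eta\simeq(\eta\rho_\eta\oplus\eta^\sigma\rho_\eta^\sigma)\otimes(1\oplus\chi^{-1}),\qquad R_1\simeq(\rho_\eta\oplus\rho_\eta^\sigma)\otimes(1\oplus\chi^{-1}).$$

*Proof.* Let $r$ be the restriction of $r_\eta$ to $\mathrm{Gal}_K$. Projecting to a Levi subgroup, we may assume that its standard representation $k^7$ is semisimple.

If $w$ is split over $F$ and $\mathrm{Frob}_w\in\mathcal N$, the semisimple part of $r(\mathrm{Frob}_w)$ is conjugate to $\iota(\eta(w),\eta(\sigma w),1)$. By Chebotarev's and Clifford's theorems,
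$$k^7=V_4\perp V_3,$$
where $\mathcal N$ acts by $\eta^*$ on $V_4$ and trivially on $V_3$. The spin representation restricted to $\mathcal N$ is $\eta^{\oplus4}\oplus(\eta^\sigma)^{\oplus4}$. So, after conjugation, $r|_{\mathcal N}=\iota(\eta,\eta^\sigma,1)$.

These characters are invariant under conjugation by $\mathrm{Gal}_K$. Hence the image of $r$ centralizes $\iota(1,-1,1)$. Centralizers of semisimple elements in $\mathrm{Spin}_7$ are connected, so the image lies in $\iota(\mathrm{SL}_2^3)$.

For almost all split $w$, with $g=\mathrm{Frob}_w$,
$$\mathrm{tr}(g|V_4)+\mathrm{tr}(g|V_3)=\eta^*(g)\,\mathrm{tr}\,c_w\,\mathrm{tr}\,c_{\sigma w}+\chi(g)+1+\chi(g)^{-1}.$$
The product $\mathrm{tr}\,c_w\,\mathrm{tr}\,c_{\sigma w}$ is determined by $r_1(g)$ and $\chi(g)$, so it depends only on $g\mathcal N$. Both signs of $\eta^*$ occur in this coset. Adding the two resulting equations gives $V_3\simeq\chi\oplus1\oplus\chi^{-1}$.

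As $\chi^2\neq1$, we may write
$$r(g)=\iota\bigl(g_1,g_2,\mathrm{diag}(\delta,\delta^{-1})\bigr),\qquad \delta^2=\chi(g).$$
The maps $g\mapsto\eta(g)\delta g_1$ and $g\mapsto\eta^\sigma(g)\delta g_2$ are well-defined homomorphisms. They have determinant $\chi$ and are trivial on $\mathcal N$. Let $\rho_\eta$ and $\rho'$ be their semisimplifications. Then
$$R_\eta\simeq(\eta\rho_\eta\oplus\eta^\sigma\rho')\otimes(1\oplus\chi^{-1}).$$

The representation $R_\eta$ is isomorphic to its $\sigma$-conjugate. Comparing isotypic parts for $\mathcal N$, the class $y=[\rho']-[\rho_\eta^\sigma]$ in the Grothendieck group satisfies $\chi y=-y$. Write $y=y_+-y_-$, where $y_+$ and $y_-$ have no common constituent. Then $y_-=\chi y_+$, and determinants give $\chi^{\dim y_+}=1$. Since $\dim y_+\le2$, we get $y=0$. This proves the first isomorphism.

By (7.1), $R_1$ and $\eta R_\eta$ have the same characteristic polynomials on $\ker\eta^*$. This subgroup surjects onto $\mathrm{Gal}_K/\mathcal N$, which gives the second isomorphism. ∎

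**Theorem 7.2.** *Theorem A holds.*

*Proof.* Choose $\eta$ with $\eta^*|_{\mathcal N}\neq1$, and put $\rho=\rho_\eta$. It is a constituent of $R_1$, so it is unramified at every good prime. Let $w$ be good.

Suppose that $\mathrm Nw\equiv-1$. Comparing the characteristic polynomial of (7.1) with the second isomorphism of Lemma 7.1 gives (ii) at $w$. At the other primes (ii) follows from (i).

Suppose that $\mathrm Nw\not\equiv-1$ and that $w$ is inert over $F$. Then $\rho(\mathrm{Frob}_w)$ and $\rho^\sigma(\mathrm{Frob}_w)$ are conjugate. Comparing traces in the same isomorphism gives (i).

Suppose finally that $\mathrm Nw\not\equiv-1$ and that $w$ is split over $F$. By weak approximation there is a quadratic character $\eta_1$, unramified above $\ell$ and above the residue characteristic of $w$, with
$$\eta_1(w)=-1,\qquad \eta_1(\sigma w)=1.$$
We can also make $\eta_1$ ramify at exactly one of two conjugate primes that are unramified for $\mathcal N$ and $\eta$. Then $\eta^*$ and $\eta_1^*$ are independent on $\mathcal N$.

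Let $\eta'$ be $\eta$ or $\eta_1$. Let $w'$ be a split prime to which (7.1) applies, with $\eta'^*(w')=-1$ and $\mathrm Nw'\not\equiv-1$. Take traces in Lemma 7.1 and divide by $1+\mathrm Nw'^{-1}$. This expresses both $a_{w'}+a_{\sigma w'}$ and $a_{w'}-a_{\sigma w'}$ in terms of $\rho_{\eta'}$. Hence
$$a_{w'}=\mathrm{tr}\,\rho_{\eta'}(\mathrm{Frob}_{w'}).$$

In particular $a_w=\mathrm{tr}\,\rho_{\eta_1}(\mathrm{Frob}_w)$. By Chebotarev's theorem, choose such a $w'$ with $\mathrm{Frob}_{w'}\in\mathrm{Frob}_w\mathcal N$ and $\eta^*(w')=\eta_1^*(w')=-1$. Both $\rho$ and $\rho_{\eta_1}$ are trivial on $\mathcal N$, so
$$\mathrm{tr}\,\rho(\mathrm{Frob}_w)=a_{w'}=\mathrm{tr}\,\rho_{\eta_1}(\mathrm{Frob}_w)=a_w .$$
This proves (i). ∎
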